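\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\kb}{\bar k}
\newcommand{\Fb}{\bar F}
\newcommand{\vb}{{\bar v}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
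\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations/Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[The birational Section Conjecture]{The birational Section Conjecture over totally real fields and over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the birational Section Conjecture (BSC), for varieties of any dimension, over $\Q$ and all totally real number fields, over all finitely generated transcendental extensions of $\Q$, and over all function fields in at least two variables over an arbitrary field. Over these fields, the $t$-liftability hypothesis in the theorems of Bresciani and Pop is therefore superfluous. Over general base fields, we extend Pop's $t$-BSC to all dimensions and to the prime $\ell=2$.
\end{abstract}

\maketitle

\section{Introduction/Motivation}

We first fix the language in which the results are stated.

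\begin{notations}
The following conventions hold in the whole paper.
\begin{itemize}
\item[-] $k$ is a field with algebraic closure $\kb$, and $G_k=\Aut(\kb|k)$.
\item[-] $K|k$ is a regular field extension, e.g.\ the function field of a geometrically integral $k$-variety, and $\Omega\supset\kb$ is an algebraic closure of $K$.
\item[-] A \emph{section for} $K|k$ is a continuous homomorphism $s:G_k\to G_K$ which splits the restriction map $G_K\to G_k$.
\item[-] A \emph{$k$-valuation} is a valuation which is trivial on $k$. It is \emph{rational} if its residue field is purely inseparable over $k$. For perfect $k$, this means that the residue field is $k$.
\end{itemize}
If $k$ is perfect and $X$ is a complete normal geometrically integral $k$-curve, then the rational valuations of $k(X)$ correspond to the points of $X(k)$.
\end{notations}

\begin{definition}
Let $s$ be a section for $K|k$.
\begin{itemize}
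\item[1)] We say that $s$ \emph{arises from} a rational valuation $w$ of $K$ if $s(G_k)$ lies in a decomposition group above $w$. If such a $w$ exists, $s$ is called \emph{geometric}.
\item[2)] We say that $s$ is \emph{$t$-birationally liftable} if there is a section $s_t$ for $K(t)|k(t)$ such that $s_t(\sigma)|_\Omega=s(\sigma|_{\kb})$ for all $\sigma\in G_{k(t)}$.
\end{itemize}
\end{definition}

The birational form of Grothendieck's Section Conjecture is the following assertion. It is usually stated for curves over finitely generated extensions of $\Q$.

\smallskip
\noindent{\bf BSC over $k$.} {\it Every section for $K|k$ arises from a unique rational valuation of $K$.}
\smallskip

The BSC holds over $p$-adic fields, by \textsc{Koenigsmann} \cite{Ko2} for curves and \textsc{Stix} \cite{St1} in higher dimension. Over number fields it is known for special curves, see \textsc{Stoll} \cite{Sto}, and for sections satisfying additional local conditions, see \textsc{Hoshi} \cite{Ho} and \textsc{Stix} \cite{St2}. Over $\Q$, \textsc{Steklov} \cite{Sk} has just reduced it to the finite ramification of the Galois representations which a section defines via the Legendre family. \textsc{Sa\"idi--Tyler} \cite{SaT} showed that the BSC over all number fields would imply the BSC over all finitely generated extensions of $\Q$. For the Section Conjecture itself, a proof over $p$-adic fields has been announced in \cite{OAI}, and special curves over finitely generated fields are treated in \cite{LW}, \cite{Zh}. We do not use these three preprints.

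For arbitrary curves over finitely generated fields, geometricity was known for $t$-birationally liftable sections. This is the \emph{$t$-BSC}, proved by \textsc{Bresciani} \cite{Br} for $k|\Q$ finitely generated. \textsc{Pop} \cite[Theorem 1.3]{Po} proved it for curves over every perfect field $k$ such that $G_k$ has a non-trivial Sylow $\ell$-subgroup for some odd $\ell\neq\chr(k)$. In \cite[\S5]{Po} he asks whether the BSC itself holds over function fields; compare also \cite{BRT}.

Our main results remove the liftability hypothesis.

\begin{theorem}[{\bf BSC over totally real fields}]\label{thmA}
Let $k$ be a totally real number field, for instance $k=\Q$, and let $K|k$ be any regular extension. Then every section for $K|k$ arises from a unique rational valuation of $K$.
\end{theorem}

\begin{theorem}[{\bf BSC over function fields}]\label{thmB}
Suppose that $k$ is
\begin{itemize}
\item[a)] finitely generated of transcendence degree $\geqslant1$ over $\Q$, or
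\item[b)] finitely generated of transcendence degree $\geqslant2$ over an arbitrary field $k_0$.
\end{itemize}
Let $K|k$ be any regular extension. Then every section for $K|k$ arises from a unique rational valuation of $K$.
\end{theorem}

The bound in b) cannot be lowered for arbitrary $k_0$. Indeed, $G_{\mathbb C(t)}$ is projective, so even the curves over $\mathbb C(t)$ without rational points have birational sections. Over general base fields we keep the liftability hypothesis and obtain the following.

\begin{theorem}[{\bf $t$-BSC in all dimensions}]\label{thmC}
Suppose that $G_k$ has an infinite Sylow $\ell$-subgroup for some prime $\ell\neq\chr(k)$, where $\ell=2$ is allowed. Let $K|k$ be any regular extension. Then every $t$-birationally liftable section for $K|k$ arises from a unique rational valuation of $K$.
\end{theorem}

For odd $\ell$, a non-trivial Sylow $\ell$-subgroup of $G_k$ is infinite. Hence Theorem \ref{thmC} contains \cite[Theorem 1.3]{Po}. All our results concern full Galois groups, and we make no claim about the minimalistic variants in \cite{Po}. Number fields with a complex place and global function fields are not covered by Theorems \ref{thmA} and \ref{thmB}.

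\begin{corollary}
Let $k$ be a totally real number field or a finitely generated transcendental extension of $\Q$. Let $X$ be a smooth proper geometrically connected $k$-variety.
\begin{itemize}
\item[1)] $X(k)\neq\emptyset$ if and only if $G_{k(X)}\to G_k$ splits.
\item[2)] A section of $\pi_1(X)\to G_k$ comes from a point of $X(k)$ if and only if it lifts to $G_{k(X)}$.
\end{itemize}
\end{corollary}

\begin{proof}
A rational valuation has a center $x\in X(k)$, and a section arising from it induces the section of $x$ on $\pi_1(X)$. Conversely, regular parameters at $x\in X(k)$ embed $k(X)$ into an iterated Puiseux series field over $k$. The absolute Galois group of that field is $G_k$, which gives the required lift.
\end{proof}

\noindent{\bf On the proofs.} A section produces a field $M\supset K$ with $G_M=G_k$, so abelian varieties over $M$ yield representations of $G_k$. For Theorem \ref{thmA} we use the fibers of a family of abelian surfaces with real multiplication over a \emph{complete} curve. Their representations are then automatically finitely ramified, and by potential modularity they come from abelian surfaces over number fields. This forces the local points of the section to avoid a fixed CM point modulo almost all ordinary primes. A suitable change of variable eliminates the remaining primes.

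Several of the ingredients have predecessors. Modularity was applied to descent obstructions by \textsc{Helm--Voloch} \cite{HV}; see also \cite{PVZ} and, for Hilbert modular varieties, \cite{BG}. Complete curves in Hilbert modular varieties were combined with potential modularity by \textsc{Alp\"oge} \cite{Al}, for effective Mordell. The avoidance of a CM point, as a way to reach the criterion of \cite{St2} for norm one tori, occurs in \cite[Proposition 3.10]{Sk}, for $j=0$ over $\Q$ and assuming finite ramification. In Theorem \ref{thmB} we compare Kummer classes with their specializations, as in \cite{SaT}. In place of the BSC over the residue fields, which is assumed there, we use a degree count in the spirit of \cite{Br}, \cite[\S4]{Po}, together with the Manin--Mumford theorem.

\smallskip
\noindent{\bf Plan of the paper.} Section 2 attaches valuations to a section, reduces the BSC to $K=k(x)$, and proves Theorem \ref{thmC}. Sections 3 and 4 prove Theorems \ref{thmA} and \ref{thmB} and are independent of each other. Section 5 lists what remains open.

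\section{Recovering valuations from sections}

\subsection{\bf The fixed field of a section}
Let $s$ be a section for $K|k$, and suppose that $G:=G_k$ is non-trivial. We let $G$ act on $\Omega$ through $s$, and set $M:=\Omega^G$. Then $M$ is perfect and $G_M=G$. For $k'|k$ algebraic, $Mk'$ is the fixed field of $G_{k'}$. Kummer theory for $k'$ and for $Mk'$ gives
\begin{equation}\label{kummer}
(Mk')^\times=k'^\times\cdot(Mk')^{\times n}\qquad\text{for all $n$ not divisible by $\chr(k)$.}
\end{equation}
A valuation of $\Omega$ is invariant under a closed subgroup $H\subset G$ if and only if its restriction to $\Omega^H$ is henselian. We need the following theorems, see \cite[\S4.4 and Theorem 5.4.3]{EP}.

\begin{fact}\label{hens}
Let $N$ be a field which is not separably closed.
\begin{itemize}
\item[1)] {\rm(F.\,K.\ Schmidt)} Two non-trivial henselian valuations of $N$ have a common non-trivial coarsening. Two henselian valuations whose residue fields are not separably closed are comparable.
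\item[2)] {\rm(Koenigsmann)} Suppose that a Sylow $\ell$-subgroup of $G_N$ is neither procyclic nor $\Z_2\rtimes\Z/2$, and has a non-trivial closed abelian normal subgroup. Then $N$ has a henselian valuation with residue characteristic $\neq\ell$ whose value group is not $\ell$-divisible.
\end{itemize}
\end{fact}

\begin{lemma}\label{crit}
The following are equivalent:
\begin{itemize}
\item[(i)] $s$ is geometric.
\item[(ii)] $\Omega$ has a $G$-invariant $k$-valuation with residue field $\kb$.
\item[(iii)] $M$ has a rational valuation.
\end{itemize}
Moreover, $s$ arises from at most one rational valuation of $K$.
\end{lemma}

\begin{proof}
By definition, (i) implies (ii). Given (ii), the residue fields of $K$ and $M$ are fixed by $G$, hence purely inseparable over $k$. This gives (i) and (iii). Given (iii), the decomposition group in $G$ of a prolongation to $\Omega$ maps onto $\Aut(\kb|k)$, hence equals $G$. This gives (ii). Finally, two valuations as in (ii) are comparable by Fact \ref{hens}, 1). As both are trivial on $\kb$ and have residue field $\kb$, they are equal.
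\end{proof}

\subsection{\bf Prolonging the valuations of the base field}
For a valuation $\vb$ of $\kb$, let $I_\vb\subset D_\vb\subset G$ be its inertia and decomposition groups.

\begin{lemma}\label{local}
Let $v$ be a discrete rank one valuation of $k$ with residue field $\kappa$. Suppose that $G_\kappa$ has an infinite Sylow $\ell$-subgroup, where $\ell\neq\chr(\kappa)$.
\begin{itemize}
\item[1)] Each prolongation $\vb$ of $v$ to $\kb$ extends to a valuation $w_\vb$ of $\Omega$, in such a way that $w_{\sigma\vb}=\sigma w_\vb$ for all $\sigma\in G$. In particular, $w_\vb$ is $D_\vb$-invariant.
\item[2)] Suppose that $\ell$ is odd and that $\kappa$ has no non-trivial henselian valuation. Then $w_\vb$ can be chosen such that its inertia group $I(w_\vb)\triangleleft I_\vb$ in $G$ has index prime to $\ell$ in $I_\vb$.
\end{itemize}
\end{lemma}

\begin{proof}
To 1): It suffices to find a $D_\vb$-invariant $w_\vb$ for one $\vb$. A Sylow $\ell$-subgroup of $D:=D_\vb$ is an extension of an infinite group by $\Z_\ell$. It is neither procyclic nor $\Z_2\rtimes\Z/2$, since in those groups every infinite closed subgroup is open. Let $w'$ be the prolongation to $\Omega$ of a valuation of $\Omega^D$ as in Fact \ref{hens}, 2). By \eqref{kummer}, $w'$ is non-trivial on the henselization $k^h$ of $k$ at $\vb$. It is henselian on $k^h$, because it is $D$-invariant. By Fact \ref{hens}, 1), $\vb$ is a coarsening of $w'|_{\kb}$. Hence $\cO_{w'}\cdot\cO_\vb$ is a $D$-invariant valuation ring which meets $\kb$ in $\cO_\vb$. Let $w_\vb$ be its valuation.

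To 2): The henselian valuation induced by $w'$ on $\kappa$ is trivial, so $w_\vb=w'$. The value group of $\Omega^D$ is not $\ell$-divisible, so $I(w_\vb)$ has a non-trivial Sylow $\ell$-subgroup. That of $I_\vb$ is $\Z_\ell$, hence that of $I_\vb/I(w_\vb)$ is finite. But $I_\vb/I(w_\vb)$ embeds into the absolute Galois group of the residue field of $\Omega^D$, which has no element of order $\ell$.
\end{proof}

\begin{lemma}[{\bf Reduction to the line}]\label{line}
Suppose that $k$ has a valuation as in Lemma \ref{local}, and that all sections for the rational function field $k(x)|k$ are geometric. Then all sections for all regular extensions $K|k$ are geometric.
\end{lemma}

\begin{proof}
Consider the valuation ring $\cO:=\cO_{w_\vb}\cdot\kb$ of $\Omega$. By Lemma \ref{crit}, it suffices to show that each $x\in M\cap\cO$ is congruent to an element of $\kb^G$. This is clear if $x$ is algebraic over $k$. Otherwise, let $\Omega_x\subset\Omega$ be the algebraic closure of $k(x)$. The action of $G$ on $\Omega_x$ is a section for $k(x)|k$. Hence $\Omega_x$ has a $G$-invariant valuation ring $\cO_x\supset\kb$ with residue field $\kb$, necessarily of rank one.

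By Fact \ref{hens}, 1), applied to the fixed field of $D_\vb$ in $\Omega_x$, we have $\cO_{w_\vb}\cap\Omega_x\subset\cO_x$. Thus $\cO\cap\Omega_x\subset\cO_x$, and the maximal ideal of $\cO_x$ lies in that of $\cO$. The residue of $x$ in $\cO_x$ is a $G$-invariant element of $\kb$, and it is also the residue of $x$ in $\cO$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{thmC}}
Let $\mathcal W$ be the set of $k$-valuations of $\Omega$ which are invariant under some open subgroup of $G$. Any two of them are henselian on a common field $Mk'$ with $k'|k$ finite. The absolute Galois groups of their residue fields there map onto $G_{k'}\neq1$, so they are comparable by Fact \ref{hens}, 1). Hence $\cO:=\bigcap_{w\in\mathcal W}\cO_w$ is a $G$-invariant valuation ring containing $\kb$. By Lemma \ref{crit}, it suffices to show that its residue field is $\kb$. Suppose not. Then there is $x\in\Omega$ such that $x-c$ is a $w$-unit for all $c\in\kb$ and all $w\in\mathcal W$.

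Apply Lemma \ref{local}, 1) to the lift $s_t$ and the non-trivial $k$-valuations $v$ of $k(t)$. The image of $D_\vb$ in $G$ is open, so $w_\vb|_\Omega\in\mathcal W$. The group $G_{\kb(t)}$ acts trivially on $\Omega$, hence it fixes $x-t$. By Kummer theory, its character on $\sqrt[\ell]{x-t}$ equals its character on $\sqrt[\ell]{a}$ for some $a\in\kb(t)^\times$.

A principal $w_\vb$-unit has a unique $\ell$-th root which is a principal unit, so $I_\vb$ fixes this root if it fixes the unit. If $\vb$ lies above $t=c$ with $c\in\kb$, then $(x-t)/(x-c)$ is a principal unit, and $\sqrt[\ell]{x-c}\in\Omega$ is fixed by $I_\vb$. Thus the order of $a$ at $c$ is divisible by $\ell$. If $\vb$ lies above $t=\infty$, then $(t-x)/t$ is a principal unit, so the order of $a$ at $\infty$ is $-1$ modulo $\ell$. This contradicts $\deg\operatorname{div}(a)=0$. \qed

\section{Proof of Theorem \ref{thmA}}

In this section $k$ is a totally real number field. By Lemmas \ref{crit} and \ref{line}, we may suppose that $K=k(x)$, and we have to show that $s$ is geometric. The symbol $\vb$ ranges over the non-trivial valuations of $\kb$. For a number field $k'\subset\kb$, we write $k'_v$ for its completion at $\vb$.

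\subsection{\bf Local points and a criterion for geometricity}
The field $\Omega^{D_\vb}$ has the same absolute Galois group as $k_v$. By \cite{Ko1}, \cite[\S2]{Ko2}, it is therefore $p$-adically closed, and it has a henselian valuation, trivial on the henselization $k^h$, whose residue field embeds into $k_v$ over $k^h$. Prolonging this valuation to $\Omega$ gives the following form of the $p$-adic BSC.

\begin{fact}\label{places}
For each $\vb$ there is a place $\lambda_\vb:\Omega\to\overline{k_v}\cup\{\infty\}$ which is the identity on $\kb$ and is equivariant for $D_\vb=G_{k_v}$.
\end{fact}

We choose these places compatibly with conjugation by $G$. Note that $\lambda_\vb$ maps $Mk'$ to $k'_v\cup\{\infty\}$. The next two lemmas are variants of results of Stoll \cite[\S8]{Sto} and Stix \cite{St2}. We include proofs in the form that we need.

\begin{lemma}\label{support}
If some $\xi\in\Omega^\times$ satisfies $\lambda_\vb(\xi)=0$ for all $\vb$, then $s$ is geometric.
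\end{lemma}

\begin{proof}
For $e\in\Omega$, the function $\xi$ has finitely many zeros on the curve with function field $\kb(\xi,e)$. Hence $Z(e):=\{\lambda_\vb(e)\}_\vb$ is a finite subset of $\PP^1(\kb)$. Fix a prime $p$.

\emph{Claim.} If $Z(e)\subset\kb^\times$, then $\lambda_\vb(e)/\lambda_{\vb'}(e)$ is a root of unity for all $\vb,\vb'$ above $p$.

Write $Z(e)=\{z_1,\dots,z_r\}$, and choose $k'|k$ finite with $z_j\in k'$ and $e\in Mk'$. Let $c_j\in H^1(G_{k'},\Z_p(1))$ be the Kummer class of $e/z_j$. On each decomposition group, one of the $c_j$ vanishes. On $H:=G_{k'(\mu_{p^\infty})}$ the $c_j$ are homomorphisms. By Chebotarev's theorem, for each $\sigma\in H$ and each $n$, some $c_j(\sigma)$ vanishes modulo $p^n$. So the image of $H$ in $\Z_p(1)^r$ is a submodule contained in the union of the coordinate hyperplanes, hence in one of them. Thus $c_j|_H=0$ for some $j$. This $c_j$ is torsion, because $H^1(G_{k'}/H,\Z_p(1))$ is torsion. For $\vb$ above $p$, it follows that $\lambda_\vb(e)/z_j$ is torsion in the $p$-adic completion of $(k'_v)^\times$, hence is a root of unity. This proves the Claim.

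Now suppose that $\lambda_\vb(e)\neq\lambda_{\vb'}(e)$ for some $e\in\Omega$ and some $\vb,\vb'$ above $p$. After applying to $e$ a suitable M\"obius transformation over $\kb$, these two values are $1$ and $2$, and $Z(e)\subset\kb^\times$. This contradicts the Claim. Hence all $\lambda_\vb$ above $p$ coincide. Their valuation ring is $G$-invariant with residue field $\kb$, and Lemma \ref{crit} applies.
\end{proof}

Let $i=\sqrt{-1}$, and let $\tau$ be the non-trivial automorphism of $M(i)|M$.

\begin{lemma}\label{torus}
Let $f\in M(i)$ be transcendental over $k$, with $f\cdot\tau(f)=1$. Suppose that $\lambda_\vb(f)\neq0,\infty$ for all $\vb$, and that $\lambda_\vb(f)$ is a unit for all $\vb$ above almost all primes. Then $s$ is geometric.
\end{lemma}

\begin{proof}
The valuations of the $\lambda_\vb(f)$ define a fractional ideal $\mathfrak a$ of $k(i)$. By \eqref{kummer}, for each $n$ there is $a_n\in k(i)^\times$ with $f\in a_nM(i)^{\times n}$. Applying the $\lambda_\vb$, we see that $a_n^{-1}\mathfrak a$ is the $n$-th power of an ideal. Let $d$ be the class number of $k(i)$. Taking $n=d$ shows that $\mathfrak a=(b)$ is principal. For every $n$, the ideal $(a_{nd}/b)$ is then the $n$-th power of a principal ideal. Hence $f/b\in\epsilon_nM(i)^{\times n}$ for some unit $\epsilon_n$ of $k(i)$.

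Since $k(i)$ is a CM field, $\epsilon_n/\tau(\epsilon_n)$ is a root of unity. Let $m$ be the number of roots of unity in $k(i)$. Then $\psi:=(f^2\tau(b)/b)^m$ is an $n$-th power in $M(i)$ for all $n$. So $\lambda_\vb(\psi)$ is an infinitely divisible element of $k(i)_v^\times$, that is, $\lambda_\vb(\psi)=1$ for all $\vb$. As $\psi$ is transcendental over $k$, Lemma \ref{support} applies to $\xi=\psi-1$.
\end{proof}

\subsection{\bf A complete family of abelian surfaces}
Let $R=\Q(\sqrt5)$. Let $E$ be the elliptic curve $\eta^2=\xi^3-\xi$ over $\Q$, which has complex multiplication by $\Z[i]$. We call an abelian variety over a local field \emph{degenerate} if it does not have potentially good reduction.

\begin{lemma}\label{family}
There exist a smooth projective geometrically connected $\Q$-curve $Y$, an abelian scheme $\cA\to Y$ of relative dimension two with an action of $\cO_R$ and an $\cO_R$-linear polarization, and a finite morphism $\pi:Y\to\PP^1_\Q$, with the following properties:
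\begin{itemize}
\item[a)] There is $z\in Y(\bar\Q)$ with $\pi(z)=0$ and $\cA_z\cong E^2$ over $\bar\Q$.
\item[b)] If $\xi\in\PP^1(\mathbb R)$ is close enough to $\infty$, all points of $\pi^{-1}(\xi)$ are real.
\item[c)] Let $\mathcal K|\Q_{11}$ be finite. If $\xi\in\PP^1(\mathcal K)$ is close enough to $\infty$, then $\cA_y$ is degenerate for all $y\in\pi^{-1}(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E_0$ be an elliptic curve over $\Q$ with multiplicative reduction at $11$. The inverse different of $R$ has a totally positive generator. This gives $E'\otimes\cO_R$ a principal $\cO_R$-linear polarization, for every elliptic curve $E'$. Set $A_0=E_0\otimes\cO_R$. Consider the fine moduli scheme over $\Q$ of principally polarized abelian surfaces $A$ with real multiplication by $\cO_R$ and an $\cO_R$-isomorphism $A[3]\cong A_0[3]$. Let $\cH$ be its connected component through the rational point $y_0$ given by $A_0$.

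Then $\cH$ is a smooth geometrically connected Hilbert modular surface. Its Baily--Borel compactification $\cH^*$ is a normal projective $\Q$-surface, and $\cH^*\setminus\cH$ is finite, see \cite{Ch}, \cite{vdG}. Via $E'\mapsto E'\otimes\cO_R$, the connected modular curve of level $3$ through $E_0$ maps to $\cH_{\bar\Q}$. So some $z\in\cH(\bar\Q)$ has fiber $E\otimes\cO_R\cong E^2$. By Bertini's theorem, a general hypersurface section $Y\subset\cH^*$ over $\Q$, of large degree and passing through $y_0$ and $z$, misses the boundary and is smooth and geometrically connected. Let $\cA\to Y$ be the universal family.

Degeneracy is an open condition on $y\in Y(\mathcal K)$. Indeed, by \cite{SeT} it means that inertia has infinite image on $T_3\cA_y$. Finite subgroups of $\GL_4(\Z_3)$ inject into $\GL_4(\mathbb F_3)$. So it also means that, for some $n$, the image of inertia on $\cA_y[3^n]$ has more than $|\GL_4(\mathbb F_3)|$ elements. And the Galois module $\cA_y[3^n]$ is locally constant in $y$, by Krasner's lemma.

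In particular, the degenerate points form an open set $U\subset Y(\Q_{11})$ containing $y_0$. Also $Y(\mathbb R)\neq\emptyset$. By Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB2}, every non-empty Zariski open subset of $Y$ has a closed point all of whose complex points are real and all of whose $\bar\Q_{11}$-points lie in $U$. Let $\Theta$ be a sum of distinct such closed points, different from the closed point $[z]$ under $z$, with $\deg\Theta\geqslant2g(Y)+\deg[z]$. The linear system $|\Theta-[z]|$ has no base points. Hence there is $\pi\in\Q(Y)$ which vanishes at $z$ and has polar divisor exactly $\Theta$. Then $\pi$ is \'etale above $\infty$, and b), c) follow from the implicit function theorem and the openness just proved.
\end{proof}

We fix these data. We spread them out, over some $\Z[1/n_0]$, to a smooth proper curve, an abelian scheme with $\cO_R$-action, and a finite flat morphism.

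Let $k'|k$ be finite and $P\in Y(Mk')$. The Tate modules $T_\ell\cA_P$ are representations of $G_{Mk'}=G_{k'}$. Since $Y$ is proper, $P$ extends over the valuation ring of $\lambda_\vb$ and specializes to a point $P_\vb\in Y(k'_v)$. Over that ring, the torsion subschemes of $\cA_P$ are finite \'etale. Hence, for \emph{all} $\vb$ and \emph{all} primes $\ell$,
\begin{equation}\label{tate}
T_\ell\cA_P\cong T_\ell\cA_{P_\vb}\quad\text{as $\cO_R[G_{k'_v}]$-modules.}
\end{equation}

\subsection{\bf Modularity}
We use the following combination of known theorems.

\begin{fact}\label{modular}
Let $k'$ be a totally real number field. Let $r_\fl:G_{k'}\to\GL_2(R_\fl)$, for $\fl$ ranging over the primes of $R$, be a weakly compatible system in the sense of \cite[\S5.1]{BLGGT}. Suppose that:
\begin{itemize}
\item[(i)] Each $r_\fl$ is absolutely irreducible with cyclotomic determinant, and has at every embedding the Hodge--Tate weights of the Tate module of an elliptic curve.
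\item[(ii)] For some $\fl$, the inertia group at some place of residue characteristic prime to $\fl$ has infinite image under $r_\fl$.
\end{itemize}
Then there are a finite extension $k''|k'$ and an abelian surface $B$ over $k''$ such that $V_\ell B\cong\bigoplus_{\fl|\ell}r_\fl$ as $\Q_\ell[G_{k''}]$-modules, for all $\ell$.
\end{fact}

Indeed, the system is irreducible, regular, and symplectic with totally odd multiplier. By \cite[Theorem 5.4.1]{BLGGT}, over some totally real $k''$ it is attached to a cuspidal Hilbert newform. This form has parallel weight two, trivial character, and Hecke field $R_0\subset R$. By (ii) and local-global compatibility \cite[Theorem 2.1.1]{BLGGT}, it is special at a finite place. By Jacquet--Langlands and \cite{Ca}, its representations therefore come from a factor $B_0$, of dimension $[R_0:\Q]$, of the Jacobian of a Shimura curve. One takes $B=B_0^{[R:R_0]}$.

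\begin{proposition}\label{surface}
Let $k'|k$ be finite and totally real, and $P\in Y(Mk')$. Suppose that $\cA_{P_\vb}$ is degenerate for some $\vb$ above $11$. Then there are a finite extension $k''|k'$ and an abelian surface $B$ over $k''$ such that $V_\ell B\cong V_\ell\cA_P$ as $G_{k''}$-modules for all $\ell$. Moreover, $B$ is not geometrically isogenous to $E^2$.
\end{proposition}

\begin{proof}
The action of $R$ gives $V_\ell\cA_P=\bigoplus_{\fl|\ell}r_\fl$, and the polarization shows that $\det r_\fl$ is cyclotomic. For $\vb$ prime to $n_0$, the point $P_\vb$ is integral because $Y$ is proper, so $\cA_{P_\vb}$ has good reduction. By \eqref{tate}, the $r_\fl$ therefore have the following properties. They are de Rham above $\ell$, with the weights required in (i). At places prime to $n_0$ they are crystalline above $\ell$ and unramified elsewhere. Their Frobenius polynomials have coefficients in $R$, do not depend on $\fl$, and have roots of absolute value $q_v^{1/2}$, where $q_v$ is the order of the residue field.

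A one-dimensional constituent of $r_\fl\otimes\bar\Q_\ell$ would be de Rham, hence attached to an algebraic Hecke character. Since $k'$ is totally real, it would be an integral power of the cyclotomic character times a character of finite order. This contradicts the absolute value $q_v^{1/2}$. So we have a weakly compatible system satisfying (i). Condition (ii) holds above $11$, by \eqref{tate}. Thus Fact \ref{modular} gives $B$. By \cite{SeT}, $B$ is degenerate at a place above $11$, whereas $E^2$ is not.
\end{proof}

\subsection{\bf Avoiding the CM point}

\begin{keylemma}\label{avoid}
Let $P$ be as in Proposition \ref{surface}, and let $\vb$ lie above a prime $p\equiv1\pmod4$.
\begin{itemize}
\item[1)] One has $P_\vb\neq z$.
\item[2)] If $p$ is larger than a bound depending on $P$, then $P_\vb$ and $z$ have distinct reductions at $\vb$.
\end{itemize}
\end{keylemma}

\begin{proof}
Let $B$ and $k''$ be as in Proposition \ref{surface}. Enlarge $k''$ so that $i\in k''$, $z\in Y(k'')$, and $\cA_z\cong E^2$ over $k''$. A bar denotes reduction over the residue field $\mathbb F_q$ of $k''_v$. Since $p$ splits in $\Z[i]$, the curve $E$ has good ordinary reduction.

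To 1): Suppose that $P_\vb=z$. By \eqref{tate}, $V_\ell B\cong V_\ell E^2$ over $k''_v$ for all $\ell$, including $\ell=p$. So $B$ has good reduction, and $\bar B$ is isogenous to $\bar E^2$ by \cite{Ta1}. Thus $\End(\bar B)\otimes\Q\cong M_2(\Q(i))$. By \cite{Ta2}, the $p$-divisible group of $B$ over the integers of $k''_v$ is isogenous to that of $E^2$. The two primes of $\Z[i]$ above $p$ split the latter into the product of an \'etale group and a group of multiplicative type, so all endomorphisms of its special fiber lift. Hence every endomorphism of $\bar B[p^\infty]$ has a non-zero multiple which lifts to $B[p^\infty]$. By the Serre--Tate theorem \cite[Theorem 1.2.1]{Ka}, every endomorphism of $\bar B$ has a non-zero multiple which lifts to $B$ over $k''_v$. So $M_2(\Q(i))$ acts on $B$ up to isogeny, and $B$ is geometrically isogenous to $E^2$. This is a contradiction.

To 2): We proceed in three steps.

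\emph{Step 1. Comparing lattices.} By Faltings' theorem \cite{Fa}, \cite{FW}, the $k''$-isogeny class of $B$ has finitely many isomorphism classes. So there is $N\geqslant1$ such that each member $B'$ admits isogenies $B\to B'\to B$ with composite $N$. Every Galois stable lattice in $V_\ell B$ is isomorphic to $T_\ell B'$ for some such $B'$. Hence, for every $\ell$, there are $G_{k''}$-equivariant maps
\begin{equation}\label{lattice}
T_\ell B\to T_\ell\cA_P\to T_\ell B\qquad\text{with composite $N$.}
\end{equation}

\emph{Step 2. An endomorphism of bounded degree.} Suppose that $p\nmid n_0$, that $B$ has good reduction at $\vb$, and that $P_\vb$ and $z$ have the same reduction. The Frobenius endomorphism of $\bar E$ is some $a+bi\in\Z[i]$ with $a^2+b^2=q$. As $\bar E$ is ordinary, $p\nmid a$, and hence $p\nmid b$. For $\ell\neq p$, \eqref{tate} gives $T_\ell\cA_P\cong T_\ell\bar E^2$ as Frobenius modules. So on $T_\ell\cA_P$, the operator $\Fr-a$ is divisible by $b$ and has square $-b^2$. By \eqref{lattice}, $N(\Fr-a)$ is divisible by $b$ on $T_\ell\bar B$ for all $\ell\neq p$. It therefore kills the \'etale group scheme $\bar B[b]$, and we obtain
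\[
\iota:=N(\Fr-a)/b\in\End(\bar B).
\]
Fix an ample line bundle $\mathcal L$ on $B$, and let $\dagger$ be the Rosati involution. From $\Fr^\dagger\Fr=q$ we get $\Fr^\dagger=2a-\Fr$, so $\iota^\dagger=-\iota$. Further, $\Fr$ is zero on the Lie algebra. Thus
\begin{equation}\label{iota}
\iota^2=-N^2,\qquad\iota^\dagger\iota=N^2,\qquad\text{$\iota$ acts on the Lie algebra by a scalar.}
\end{equation}

\emph{Step 3. Passing to characteristic zero.} Spread out $(B,\mathcal L)$ over a dense open $S\subset\operatorname{Spec}\cO_{k''}$. The endomorphisms satisfying \eqref{iota} form a closed subscheme of the scheme of endomorphisms. It is of finite type over $S$. Indeed, $\iota^*\mathcal L$ is numerically equivalent to $\mathcal L^{N^2}$, so the graphs of these endomorphisms have a fixed Hilbert polynomial.

If 2) were false, the image of this subscheme in $S$ would be infinite by Step 2. Being constructible, it would contain the generic point. So $B(\mathbb C)=\mathbb C^2/\Lambda$ would have an endomorphism acting as the scalar $\pm Ni$. Then $\Lambda\otimes\Q$ is a $\Q(i)$-subspace of $\mathbb C^2$, and $B$ is geometrically isogenous to $E^2$. This is again a contradiction.
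\end{proof}

\subsection{\bf Concluding the proof of Theorem \ref{thmA}}
The next lemma removes the primes about which Key Lemma \ref{avoid} says nothing.

\begin{lemma}\label{split}
There is a finite Galois extension $L|k$ with $i\in L$ such that every finite place of $k$ which splits completely in $L$ lies above a prime $p\equiv1\pmod4$.
\end{lemma}

\begin{proof}
For $\sigma\in G_\Q$, let $n(\sigma)$ be the least $n\geqslant1$ with $\sigma^n\in G_k$. This function is locally constant, so
\[
\Phi:=\{\sigma^{n(\sigma)}\mid\sigma\in G_\Q,\ \sigma(i)=-i\}
\]
is a compact subset of $G_k$. It does not contain $1$. Indeed, if $\sigma\neq1$ has finite order, then it is a complex conjugation by Artin--Schreier. It then lies in $G_k$, as $k$ is totally real, and so $\sigma^{n(\sigma)}=\sigma\neq1$. Choose $L\ni i$ with $G_L\cap\Phi=\emptyset$.

If $\vb$ lies above $p\not\equiv1\pmod 4$, its decomposition group in $G_\Q$ contains some $\sigma$ with $\sigma(i)=-i$. Then $\sigma^{n(\sigma)}$ lies in $D_\vb$ but not in $G_L$. So $\vb|_k$ does not split completely in $L$.
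\end{proof}

Write $L=k(\alpha)$ with $\alpha$ integral. Let $g$ and $h$ be the minimal polynomials of $\alpha$ over $k(i)$ and over $k$. Then $h=g\cdot g^\tau$, and $g\neq g^\tau$. The polynomial $h$ has no root in a real completion of $k$, because $i\in L$. By Lemma \ref{split}, it has no root in a completion above $11$ either. So $|h|$ has a positive lower bound on each of these finitely many completions. Put $c=(12/11)^n$, with $n$ so large that on each of them all values of $c\,h$ are close enough to $\infty$ for Lemma \ref{family}, b), c). Consider the finite $G$-set
\[
\mathcal P:=\{P\in Y(\Omega)\mid\pi(P)=c\,h(x)\}.
\]

\emph{Claim 1. Key Lemma \ref{avoid} applies to each $P\in\mathcal P$.}

For each real embedding of $k$ and each $\xi\in\mathbb R$, all points of $\pi^{-1}(c\,h(\xi))$ are real. By Tarski's principle, the same holds over every real closed field containing $k$. If $\gamma\in G$ is a complex conjugation, then $\Omega^\gamma$ is such a field, and it contains $x$. Hence $\gamma$ acts trivially on $\mathcal P$. Thus $\mathcal P\subset Y(Mk')$ for a finite totally real extension $k'|k$. For $\vb$ above $11$ we have $\pi(P_\vb)=c\,h(\lambda_\vb(x))$ with $\lambda_\vb(x)\in\PP^1(k_v)$, so $\cA_{P_\vb}$ is degenerate. This proves Claim 1.

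\smallskip
\emph{Claim 2. Set $x_\vb=\lambda_\vb(x)$. Then $h(x_\vb)\neq0$ for all $\vb$. Moreover, $h(x_\vb)$ has positive valuation only for $\vb$ above finitely many primes.}

If $h(x_\vb)=0$, then $h$ has a root in $k_v$, so $p\equiv1\pmod4$ by Lemma \ref{split}. Since $\pi$ is finite and flat, $\lambda_\vb$ maps $\mathcal P$ onto $\pi^{-1}(0)$. Hence $P_\vb=z$ for some $P\in\mathcal P$, which contradicts Key Lemma \ref{avoid}, 1).

Now let $h(x_\vb)$ have positive valuation, where $p$ is prime to $n_0$, to $c$, and to the discriminant of $h$. Then $x_\vb$ is integral, and $h$ has a root in $k_v$ by Hensel's lemma. So again $p\equiv1\pmod 4$. By finite flatness, $\mathcal P$ maps onto $\pi^{-1}(c\,h(x_\vb))$, and this fiber reduces onto the fiber of $\pi$ above $0$ in characteristic $p$. Hence some $P_\vb$ has the same reduction as $z$. As $\mathcal P$ is finite, Key Lemma \ref{avoid}, 2) bounds $p$. This proves Claim 2.

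\smallskip
Finally, set $f=g(x)/g^\tau(x)\in M(i)$. It is transcendental over $k$, and $f\cdot\tau(f)=1$. If $x_\vb$ is $\infty$ or is not integral, then $\lambda_\vb(f)$ is a unit, because $g$ and $g^\tau$ are monic of the same degree with integral coefficients. If $x_\vb$ is integral, then $g(x_\vb)$ and $g^\tau(x_\vb)$ are integral with product $h(x_\vb)$. By Claim 2, both are non-zero, and both are units above almost all primes. By Lemma \ref{torus}, $s$ is geometric. \qed

\section{Proof of Theorem \ref{thmB}}

\subsection{\bf Preparation for the proof}
After enlarging $k_0$, the field $k$ is finite over $F_0(t)$, where $F_0=\Q$ or $F_0=k_0(u)$. By Lemmas \ref{crit} and \ref{line}, we may suppose that $K=k(x)$, and we have to verify condition (ii) of Lemma \ref{crit}. This condition does not change if we adjoin the perfect closure of $F_0$ to $k$. So from now on $k=F(C)$, where $F$ is finite over the perfect closure of $F_0$, and $C$ is a smooth projective geometrically connected $F$-curve.

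Fix an odd prime $\ell\neq\chr(k)$. The finite extensions of $F_0$ are Hilbertian, so they have no non-trivial henselian valuation \cite[Lemma 15.5.4]{FJ}. Their absolute Galois groups have infinite Sylow $\ell$-subgroups, as one sees by adjoining roots of $2$ or of $u$. Both properties pass to purely inseparable extensions. Hence Lemma \ref{local} gives valuations $w_\vb$ for all $\vb$ above the closed points of $C$, and they satisfy:
\begin{itemize}
\item[$(*)$] If $I\subset I_\vb$ is open, then a continuous homomorphism from $I$ to a pro-$\ell$ group which is trivial on $I\cap I(w_\vb)$ is trivial.
\end{itemize}
For an element $e\in\Omega$, or an $\Omega$-point $e$ of a proper $\Fb$-variety, we write $e(\vb)$ for its reduction at $w_\vb$. The residue field of $w_\vb$ contains $\Fb$, but it may be larger.

\begin{lemma}\label{many}
There are infinitely many closed points of $C$ above which $x(\vb)\in\PP^1(\Fb)$.
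\end{lemma}

\begin{proof}
By equivariance, this condition, and the value $x(\vb)$ when it holds, depend only on the point of $C(\Fb)$ below $\vb$. Suppose that it holds only on a finite set $S\subset C(\Fb)$. Choose $c\in\Fb$ different from the values of $x$ on $S$, and choose $v_1\in C(\Fb)\setminus S$. By Riemann--Roch, there is $a\in\Fb(C)$ which vanishes on $S$ and has polar divisor $nv_1$ with $\ell\nmid n$. Put $f=1-a/(x-c)$.

Above $S$, the element $f$ is a principal $w_\vb$-unit. Outside $S$, the residue $x(\vb)$ is transcendental over $\Fb$. So $f$ is a $w_\vb$-unit above all points other than $v_1$, and $f/a$ is a $w_\vb$-unit above $v_1$. By \eqref{kummer}, there is $b\in\Fb(C)^\times$ such that $f/b$ is an $\ell$-th power in $M\Fb$. By $(*)$, the group $I_\vb$ fixes the $\ell$-th roots of every $w_\vb$-unit of $M\Fb$. Hence $\operatorname{div}(b)\equiv-nv_1$ modulo $\ell$, which contradicts $\deg\operatorname{div}(b)=0$.
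\end{proof}

In this section, $E$ is an elliptic curve over $F_0$ with $j$-invariant $1/2$ if $F_0=\Q$, and $u$ if $F_0=k_0(u)$. Thus $\End(E_{\Fb})=\Z$. We set $V=V_\ell E$.

\begin{fact}\label{ell}
The following hold:
\begin{itemize}
\item[1)] For $F'|F$ finite, the Kummer map $E(F')\otimes\Q_\ell\to H^1(G_{F'},V)$ is injective.
\item[2)] An irreducible closed subvariety of $E^n_{\Fb}$ in which the torsion points are dense is the translate of an abelian subvariety by a torsion point.
\item[3)] If $\Fb\subset\Lambda_1\subsetneq\Lambda_2$ are algebraically closed fields, then $E(\Lambda_2)/E(\Lambda_1)$ has infinite rank.
\end{itemize}
\end{fact}

\begin{proof}
Over finite extensions of $F_0$, the points of $E$ form a finitely generated group, by Mordell--Weil and Lang--N\'eron. Assertion 1) follows by passing to the limit over purely inseparable extensions. Assertion 2) is the Manin--Mumford theorem, see \cite{Ra} and \cite[\S3]{PR}. The exceptions in characteristic $p$ involve abelian varieties over $\bar{\mathbb F}_p$, and they do not occur because $j(E)$ is transcendental over $\mathbb F_p$.

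For 3), let $y\in\Lambda_2\setminus\Lambda_1$. For $c\in\Lambda_1$, a point $P_c$ with abscissa $1/(y-c)$ generates a separable quadratic extension of $\Lambda_1(y)$ which is ramified at $y=c$. Choose $c_1,c_2,\dots$ such that $y=c_n$ is unramified in the preceding extensions. Then some automorphism over $\Lambda_1(y)$ fixes $P_{c_1},\dots,P_{c_{n-1}}$ and negates $P_{c_n}$. So these points are independent modulo $E(\Lambda_1)$.
\end{proof}

The next lemma is probably known to experts. We include a proof because $k_0$ is arbitrary.

\begin{lemma}\label{hom}
Let $F'|F$ be finite, and let $J$ be a Jacobian over $F'$. Then the map $\Hom_{F'}(J,E)\otimes\Q_\ell\to\Hom_{G_{F'}}(V_\ell J,V)$ is surjective.
\end{lemma}

\begin{proof}
Over finitely generated fields, the corresponding statement holds for any two abelian varieties, by Faltings, Zarhin and Mori; see \cite{FW}, \cite{MB1}, \cite{Za}. This settles the case $F_0=\Q$. Let $F_0=k_0(u)$. By duality, and by taking Galois invariants, it suffices to show that each equivariant $\varphi:V\to V_\ell J$ lies in $\Hom_{\Fb}(E,J)\otimes\Q_\ell$.

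Choose $F_2|\kb_0(u)$ finite such that $J$ is defined over $F_2$, $\varphi$ is $G_{F_2}$-equivariant, and $E$ and $J$ are semistable over $F_2$. These data descend to the function field $F_1$ of a smooth proper geometrically connected curve over a finitely generated field $k_1\subset\kb_0$, with $F_2=F_1\kb_0$. We may assume that some pole $\fp$ of $u$ is $k_1$-rational, and that $E$ and $J$ have semistable reduction at $\fp$ with split tori. The image of $G_{F_2}$ in $G_{F_1}$ is $\Delta:=\ker(G_{F_1}\to G_{k_1})$. We have $I_\fp\subset\Delta$ and $G_{F_1}=\Delta D_\fp$.

Let $V^t\subset V$ and $V^tJ\subset V_\ell J$ be the toric parts at $\fp$. As $E$ has multiplicative reduction, the line $V^t$ is spanned by the $(\sigma-1)V$ with $\sigma\in I_\fp$. By semistability, $(\sigma-1)V_\ell J\subset V^tJ$. So restriction defines a $D_\fp$-equivariant map
\[
\Hom_\Delta(V,V_\ell J)\to\Hom(V^t,V^tJ).
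\]
It is injective, because $V$ is an irreducible $\Delta$-module by Igusa's theorem \cite{Ig}. The group $D_\fp$ acts on both toric parts by the cyclotomic character, so it acts trivially on the target. Hence $\varphi$ commutes with $\Delta D_\fp=G_{F_1}$. As $F_1$ is finitely generated, the lemma follows.
\end{proof}

\subsection{\bf From Kummer classes to points}

\begin{keylemma}\label{retract}
For every $P\in E(\Omega)$ there is $Q\in E(\kb)$ such that $P(\vb)-Q(\vb)$ is torsion for all $\vb$ with $P(\vb)\in E(\Fb)$.
\end{keylemma}

\begin{proof}
We may assume that $P(\vb_0)\in E(\Fb)$ for some $\vb_0$. After subtracting this constant point, $P(\vb_0)=0$. Choose a finite extension $k'=F'(C')$ of $k$ such that $P\in E(Mk')$ and the point $v_0\in C'$ below $\vb_0$ is $F'$-rational. Let $\delta:E(Mk')\otimes\Q_\ell\to H^1(G_{k'},V)$ be the Kummer map.

The restriction of $\delta(P)$ to $I_\vb\cap G_{k'}$ is a homomorphism to $T_\ell E$. It vanishes on $I(w_\vb)\cap G_{k'}$, because $E$ has good reduction at $w_\vb$. By $(*)$, it is zero. Hence $\delta(P)\in H^1(\pi_1(C'),V)$. If $P(\vb)\in E(\Fb)$, then $P(\vb)$ is fixed by $D_\vb\cap G_{k'}$, so it is rational over the residue field of the point of $C'$ below $\vb$. Reducing the $\ell^n$-division points of $P$ shows that the value of $\delta(P)$ at this point is the Kummer class of $P(\vb)$. The same statements hold for all points of $E(k')$.

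Let $J$ be the Jacobian of $C'$. In the exact sequence
\[
0\to H^1(G_{F'},V)\to H^1(\pi_1(C'),V)\to\Hom_{G_{F'}}(V_\ell J,V),
\]
the first map is split by evaluation at $v_0$. Identify $\Hom_{F'}(J,E)$ with the group $H$ of those points of $E(k')$ which vanish at $v_0$. For such a point, the second map sends its Kummer class to the induced map on Tate modules. By Lemma \ref{hom}, we get $\delta(P)=\delta(\xi)$ for some $\xi\in H\otimes\Q_\ell$. By Fact \ref{ell}, 1), it follows that
\[
P(\vb)\otimes1=\xi(\vb)\quad\text{in }E(\Fb)\otimes\Q_\ell,\qquad\text{whenever }P(\vb)\in E(\Fb).
\]
Apply a $\Q$-linear retraction $\Q_\ell\to\Q$ to the coefficients. This gives $\xi'\in H\otimes\Q$ with $P(\vb)\otimes1=\xi'(\vb)$ in $E(\Fb)\otimes\Q$ for the same $\vb$. Any $Q\in E(\kb)$ representing $\xi'$ has the required property.
\end{proof}

\subsection{\bf Concluding the proof of Theorem \ref{thmB}}
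Call a sequence $\bv=(\vb_n)_{n\geqslant1}$ \emph{admissible} if the $\vb_n$ lie above distinct closed points of $C$, and $x(\vb_n)\in\PP^1(\Fb)$ for all $n$. Such sequences exist by Lemma \ref{many}. Fix a non-principal ultrafilter $\mathcal U$ on the index set; ``almost all'' refers to $\mathcal U$. For $\bv$ admissible, set
\[
\cO_\bv:=\{e\in\Omega\mid w_{\vb_n}(e)\geqslant0\text{ for almost all }n\}.
\]
This is a valuation ring of $\Omega$. It contains $\kb$, because an element of $\kb$ has poles above finitely many points of $C$. Its residue field $\Lambda_\bv$ is $\Omega$ if $\cO_\bv=\Omega$, and $\kb$ otherwise.

The map $e\mapsto(e(\vb_n))_n$ embeds $\Lambda_\bv$ into the ultraproduct of the residue fields of the $w_{\vb_n}$. The image lies in the ultrapower $\Fb^{\,\mathcal U}$. Indeed, this subfield is algebraically closed and contains the image of $\kb$, and if $\cO_\bv=\Omega$ it also contains the image of $x$.

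Let $\cT_\bv\subset E(\Lambda_\bv)$ be the subgroup of points whose image in $E(\Fb^{\,\mathcal U})$ is represented by a sequence of torsion points. Then $\cT_\bv$ has rank at most $2$. To see this, let $Z\subset E^3_{\Fb}$ be the Zariski closure of a triple of points of $\cT_\bv$. We have $\dim Z\leqslant\operatorname{trdeg}(\Lambda_\bv|\Fb)\leqslant2$. For each closed $Z'\subsetneq Z$, almost all members of the representing sequence lie in $Z\setminus Z'$. So the torsion points are dense in $Z$. By Fact \ref{ell}, 2) and $\End(E_{\Fb})=\Z$, the three points are linearly dependent.

For $P\in E(\Omega)$, let $P_\bv\in E(\Lambda_\bv)$ be its reduction at $\cO_\bv$. By the above, $P(\vb_n)\in E(\Fb)$ for almost all $n$. So the point $Q$ of Key Lemma \ref{retract} satisfies
\begin{equation}\label{cong}
P_\bv-Q\in\cT_\bv\qquad\text{for every admissible }\bv.
\end{equation}
If $\cO_\bv=\Omega$, this gives $E(\Omega)=E(\kb)+\cT_\bv$, contrary to Fact \ref{ell}, 3). Hence $\cO_\bv$ has rank one and residue field $\kb$.

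Let $\sigma\in G$. Since $x$ is fixed by $G$, the sequence $\sigma\bv$ is admissible, and $\cO_{\sigma\bv}=\sigma\cO_\bv$. Suppose that $\cO_{\sigma\bv}\neq\cO_\bv$, and let $A\in E(\kb)$. By the approximation theorem, applied to abscissas, there is $P\in E(\Omega)$ with $P_\bv=\pm A$ and $P_{\sigma\bv}=0$. Then \eqref{cong} gives $A\in\cT_\bv+\cT_{\sigma\bv}$. So $E(\kb)$ has rank at most $4$, again contrary to Fact \ref{ell}, 3). Therefore $\cO_\bv$ is $G$-invariant, and $s$ is geometric by Lemma \ref{crit}. \qed

\section{Final comments/Open questions}

One would like to have the BSC over all infinite finitely generated fields. Theorems \ref{thmA} and \ref{thmB} leave open exactly the fields in the first two questions below.

\begin{itemize}
\item[1)] Prove the BSC over number fields with a complex place. We used total reality for the units in Lemma \ref{torus}, for the ordinary primes in Lemma \ref{split}, and above all for the existence of $B$ in Proposition \ref{surface}.
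\item[2)] Prove the BSC over global function fields. Here the method of Section 3 lacks an analogue of Fact \ref{places}.
\item[3)] For which further fields $k_0$ does the BSC hold over function fields in one variable over $k_0$? This is the part of the question in \cite[\S5]{Po} which Theorem \ref{thmB} does not answer.
\item[4)] Do Theorems \ref{thmA} and \ref{thmB} have minimalistic versions in the sense of \cite{Po}? Our proofs use Tate modules over finite extensions of $K$, and the abelian-by-central quotients do not see these.
\end{itemize}

\begin{thebibliography}{BLGGT}

\bibitem[Al]{Al} Alp\"oge, L., {\it Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem[BG]{BG} Baldi, G.\ and Grossi, G., {\it Finite descent obstruction for Hilbert modular varieties}, Canad.\ Math.\ Bull.\ {\bf64} (2021); arXiv:1910.12303.

\bibitem[BLGGT]{BLGGT} Barnet-Lamb, T., Gee, T., Geraghty, D.\ and Taylor, R., {\it Potential automorphy and change of weight}, Ann.\ of Math.\ {\bf179} (2014), 501--609.

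\bibitem[BRT]{BRT} Bogomolov, F., Rovinsky, M.\ and Tschinkel, Y., {\it Homomorphisms of multiplicative groups of fields preserving algebraic dependence}, Eur.\ J.\ Math.\ (2019), 656--685; arXiv:1709.00639.

\bibitem[Br]{Br} Bresciani, G., {\it On the birational section conjecture with strong birationality assumptions}, Invent.\ Math.\ {\bf235} (2024), 129--150.

\bibitem[Ca]{Ca} Carayol, H., {\it Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann.\ Sci.\ \'ENS {\bf19} (1986), 409--468.

\bibitem[Ch]{Ch} Chai, C.-L., {\it Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann.\ of Math.\ {\bf131} (1990), 541--554.

\bibitem[EP]{EP} Engler, A.\,J.\ and Prestel, A., Valued Fields, Springer, 2005.

\bibitem[Fa]{Fa} Faltings, G., {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent.\ Math.\ {\bf73} (1983), 349--366.

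\bibitem[FW]{FW} Faltings, G., W\"ustholz, G.\ et al., Rational Points, Vieweg, 1984.

\bibitem[FJ]{FJ} Fried, M.\ and Jarden, M., Field Arithmetic, third edition, Springer, 2008.

\bibitem[vdG]{vdG} van der Geer, G., Hilbert Modular Surfaces, Springer, 1988.

\bibitem[HV]{HV} Helm, D.\ and Voloch, J.\,F., {\it Finite descent obstruction on curves and modularity}, Bull.\ London Math.\ Soc.\ {\bf43} (2011), 805--810.

\bibitem[Ho]{Ho} Hoshi, Y., {\it Conditional results on the birational section conjecture over small number fields}, in: Automorphic Forms and Galois Representations, Vol.\ 2, Cambridge Univ.\ Press, 2014.

\bibitem[Ig]{Ig} Igusa, J., {\it Fibre systems of Jacobian varieties III}, Amer.\ J.\ Math.\ {\bf81} (1959), 453--476.

\bibitem[Ka]{Ka} Katz, N., {\it Serre--Tate local moduli}, in: Surfaces alg\'ebriques, LNM 868, Springer, 1981, 138--202.

\bibitem[Ko1]{Ko1} Koenigsmann, J., {\it From $p$-rigid elements to valuations (with a Galois-characterization of $p$-adic fields)}, J.\ reine angew.\ Math.\ {\bf465} (1995), 165--182.

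\bibitem[Ko2]{Ko2} Koenigsmann, J., {\it On the `section conjecture' in anabelian geometry}, J.\ reine angew.\ Math.\ {\bf588} (2005), 221--235.

\bibitem[LW]{LW} Luo, M.\ and Watanabe, T., {\it The section conjecture over function fields of powers of curves}, arXiv:2612.41407.

\bibitem[MB1]{MB1} Moret-Bailly, L., Pinceaux de vari\'et\'es ab\'eliennes, Ast\'erisque {\bf129} (1985).

\bibitem[MB2]{MB2} Moret-Bailly, L., {\it Groupes de Picard et probl\`emes de Skolem II}, Ann.\ Sci.\ \'ENS {\bf22} (1989), 181--194.

\bibitem[OAI]{OAI} OpenAI, {\it The $p$-adic section conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[PVZ]{PVZ} Patrikis, S., Voloch, J.\,F.\ and Zarhin, Y., {\it Anabelian geometry and descent obstructions on moduli spaces}, Algebra Number Theory {\bf10} (2016), 1191--1219.

\bibitem[PR]{PR} Pink, R.\ and Roessler, D., {\it On $\psi$-invariant subvarieties of semiabelian varieties and the Manin--Mumford conjecture}, J.\ Algebraic Geom.\ {\bf13} (2004), 771--798.

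\bibitem[Po]{Po} Pop, F., {\it Generalizations and minimalistic refinements of the $t$-birational Section Conjecture}, arXiv:2604.26131.

\bibitem[Ra]{Ra} Raynaud, M., {\it Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion}, in: Arithmetic and Geometry I, Birkh\"auser, 1983, 327--352.

\bibitem[SaT]{SaT} Sa\"idi, M.\ and Tyler, M., {\it On the birational section conjecture over finitely generated fields}, Algebra Number Theory {\bf15} (2021); arXiv:1909.12099.

\bibitem[SeT]{SeT} Serre, J.-P.\ and Tate, J., {\it Good reduction of abelian varieties}, Ann.\ of Math.\ {\bf88} (1968), 492--517.

\bibitem[Sk]{Sk} Steklov, B., {\it A $\GL_2$-characterization of the birational section conjecture over $\Q$}, arXiv:2612.15698.

\bibitem[St1]{St1} Stix, J., {\it Birational $p$-adic Galois sections in higher dimensions}, Israel J.\ Math.\ {\bf198} (2013), 49--61.

\bibitem[St2]{St2} Stix, J., {\it On the birational section conjecture with local conditions}, Invent.\ Math.\ {\bf199} (2015), 239--265.

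\bibitem[Sto]{Sto} Stoll, M., {\it Finite descent obstructions and rational points on curves}, Algebra Number Theory {\bf1} (2007), 349--391.

\bibitem[Ta1]{Ta1} Tate, J., {\it Endomorphisms of abelian varieties over finite fields}, Invent.\ Math.\ {\bf2} (1966), 134--144.

\bibitem[Ta2]{Ta2} Tate, J., {\it $p$-divisible groups}, in: Proc.\ Conf.\ Local Fields (Driebergen), Springer, 1967, 158--183.

\bibitem[Za]{Za} Zarhin, Y., {\it Abelian varieties over fields of finite characteristic}, Cent.\ Eur.\ J.\ Math.\ {\bf12} (2014), 659--674.

\bibitem[Zh]{Zh} Zhou, Z.-P., {\it The section conjecture for projective Fermat curves over the rational numbers}, arXiv:2612.37200.

\end{thebibliography}
\end{document}
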